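# On the Mean Discrepancy of Point Sets with Respect to Rotated Polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1993, Beck and Chen showed that $N$ points can be placed in the two-dimensional torus so that their $L^1$-discrepancy with respect to the similar copies of a convex polygon is $O((\log N)^2)$. We prove that this bound is sharp. More generally, for every convex polytope in every dimension $d\ge2$, the smallest possible $L^1$-discrepancy has order $(\log N)^d$. We also determine the order of the $L^p$-discrepancy for $1<p<2$.

The proof adapts the ridgelet analysis of functions cut off across hyperplanes in [OG16]. Localisation in angle and space, used there to bound the number of large coefficients, serves here to find disjoint regions on which the discrepancy is large.

## 1 Introduction

Since the work of Roth [Ro54], discrepancy theory has studied how evenly a finite point set can be spread relative to a family of test sets. Orthogonality has led to many sharp results in $L^2$. Much less is known in $L^1$, because the $L^2$-norm may be carried by a small proportion of the test sets. We refer to [Ma99] for background.

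### 1.1 Rotation-Invariant Discrepancy

Let $d\ge2$ and let $K\subset\mathbb R^d$ be a convex body. Let $\nu$ be the counting measure of $N$ points in $\mathbb T^d$, regarded as a periodic measure on $\mathbb R^d$. Its discrepancy function is
$$D(x,R,r):=\nu(x+rRK)-Nr^d|K|,\qquad (x,R,r)\in\mathbb T^d\times \mathrm{SO}(d)\times(0,1].$$
Each factor carries its uniform probability measure. We write $\mathfrak D_p(K,N)$ for the infimum of $\|D\|_p$ over all $N$-point sets. Beck [Be87] proved $\mathfrak D_2\gtrsim N^{\frac12-\frac1{2d}}$, and this is sharp [BC90].

### 1.2 Motivation: Flat Boundaries

For polytopes, the $L^1$-norm can be far smaller. Beck and Chen [BC93b] proved $\mathfrak D_1\lesssim(\log N)^2$ for convex polygons. Brandolini, Colzani and Travaglini [BCT97] treated the cubic grid in all dimensions, without averaging in $r$. They obtained the upper bounds $(\log N)^d$ for $p=1$ and $N^{(1-1/d)(1-1/p)}$ for $p>1$. Their $L^1$ lower bound, for the grid and a simplex, is $(\log N)^{d-1}$.

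This leaves open whether other point sets do better than the grid. For arbitrary point sets, we know of no lower bound beyond the order $\sqrt{\log N}$ in the theorem of Halász [Ha81] on axis-parallel corners.

### 1.3 Main Result

**Theorem 1.1.** *Let $K\subset\mathbb R^d$, $d\ge2$, be a convex polytope with non-empty interior. Then, for all $N\ge2$,*
$$\mathfrak D_1(K,N)\sim(\log N)^d,\qquad \mathfrak D_p(K,N)\sim N^{(1-\frac1d)(1-\frac1p)}\quad(1<p\le2).$$

The contribution of this paper is the lower bound for $p<2$, and most of the work concerns $p=1$.

Our starting point is the method of Obermeier and Grohs [OG16], which builds on Candès [Ca01]. They split the Fourier transform of a function cut off at a hyperplane (a "mutilated" function) into a regular part and a trace term. They then localise the ridgelet coefficients in angle and space, and count those above a threshold.

Iterating this splitting through the faces of $K$ expresses ridgelet coefficients of $\nu$ in terms of $D$, for about $(\log N)^d$ shapes of thin plates. On average, each shape forces a constant amount of $L^1$-mass. The difficulty is to add these amounts. Plates of different volumes turn out to produce different heights of $D$, while plates of equal volume are separated by a maximal estimate of Córdoba [Co77].

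The use of empty boxes goes back to [Ro54]. Counting coefficients that are large relative to their natural size, as a substitute for orthogonality in $L^1$, is in the spirit of [CDDD03].

### 1.4 Impact

The lower bounds also hold for points with non-negative weights of total mass $N$. Hence, for $1\le p\le2$, no positive cubature rule estimates the volume of a randomly placed polytope better than the cubic grid does, up to a constant. By contrast, the order of the $L^1$-discrepancy for axis-parallel corners in $d\ge3$ is, to our knowledge, still unknown.

### 1.5 Outline

Section 2 collects the tools and introduces the ridgelets. Section 3 recalls the upper bounds, which are our benchmark. The lower bounds are proved in Section 4.

### 1.6 Notation

We write $x=(x',x_d)$, $\langle x\rangle=\sqrt{1+|x|^2}$ and $\hat f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}\,dx$. The determinant of a positive diagonal matrix $L$ is $|L|$, and $\langle\nu,f\rangle=\int f\,d\nu$. Constants $c,C$, and those implicit in $\lesssim$ and $\sim$, depend only on $K$ and $p$. Throughout, $\Delta:=\|D\|_1$. Definitions and remarks end with $\triangle$.

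## 2 Preparations

From now on, $\nu$ is any non-negative measure on $\mathbb T^d$ of mass $N$ supported on at most $N$ points.

### 2.1 A Maximal Estimate

**Lemma 2.1** ([Co77]). *Let $M\ge2$ and consider a finite family of translates of the sets*
$$\{x:\ |x'|_\infty\le1,\ |x_d-kx_1|\le1\},\qquad 0\le k\le M.$$
*If $u\ge0$ has mean at least $\tau$ on each member, then their union has measure $\lesssim\tau^{-2}\log M\,\|u\|_2^2$.*

*Proof.* Córdoba's theorem states that the planar maximal operator over all $1\times M^{-1}$ rectangles containing a point has $L^2$-norm $\lesssim\sqrt{\log M}$. For $d=2$, apply it after dividing $x_2$ by $M$. For $d>2$, first average $u$ over translates of $[-2,2]^{d-2}$ in the remaining variables, and then argue in each $(x_1,x_d)$-plane. $\square$

### 2.2 Polytopes & Mutilated Functions

A *flag* is a chain of faces $\{v\}=F_0\subset\dots\subset F_d=K$ with $\dim F_j=j$. Let $P_j$ be the orthogonal projection onto the direction space of $F_j$, and let $n_j$ be the outer unit normal of $F_{j-1}$ in $F_j$. The vectors $n_1,\dots,n_d$ are orthonormal.

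**Lemma 2.2.** *Whenever the denominators are non-zero,*
$$\widehat{\mathbf 1_{rK}}(\xi)=\sum_{\text{flags}}e^{-2\pi i r v\cdot\xi}\prod_{j=1}^d\frac{n_j\cdot\xi}{-2\pi i|P_j\xi|^2}.\tag{2.1}$$
*Moreover, for all $\xi$ and $0<r\le1$,*
$$|\widehat{\mathbf 1_{rK}}(\xi)|\lesssim\sum_{\text{flags}}\prod_{j=1}^d\langle n_j\cdot\xi\rangle^{-1}.\tag{2.2}$$

*Proof.* This classical formula is the splitting of [Ca01, OG16] for a constant function, whose regular part vanishes. The divergence theorem gives
$$\int_{F_j}e^{-2\pi i x\cdot\xi}=\sum_{F_{j-1}\subset F_j}\frac{n_j\cdot\xi}{-2\pi i|P_j\xi|^2}\int_{F_{j-1}}e^{-2\pi i x\cdot\xi},$$
and iteration yields (2.1). For (2.2), stop as soon as $|P_j\xi|\le1$, estimate trivially, and use $|P_j\xi|\ge|n_j\cdot\xi|$. $\square$

Rigid motions of $K$ do not change $\|D\|_p$. We therefore assume that $K\cap\operatorname{span}(e_1,\dots,e_j)$ is a $j$-dimensional face for $j=0,\dots,d$. In particular, $0$ is a vertex.

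**Definition 2.3.** A matrix $L=\operatorname{diag}(\ell_1,\dots,\ell_d)$ with positive diagonal is *admissible* if $\ell_1\le\eta$ and $\ell_{j+1}\le\eta\ell_j$ for all $j<d$. Here $\eta=\eta(K)$ is a small constant.

For each direction of an edge of $K$, choose the direction vector $u$ whose last non-zero coordinate, with index $j(u)$, equals $1$. Set $h_u:=\ell_{j(u)}u/10$. For each set $I$ of these vectors, let $h_I:=\sum_{u\in I}h_u$, and define
$$\varphi_r(x):=\sum_I(-1)^{|I|}\mathbf 1_{rK}(x-h_I),\qquad X_L(x,R,r):=\sum_I(-1)^{|I|}D(x+Rh_I,R,r).$$
The volume terms cancel, so $X_L(x,R,r)=\langle\nu,\varphi_r(R^{-1}(\cdot-x))\rangle$. Note also that $|L^{-1}h_I|\lesssim1$. $\triangle$

**Lemma 2.4.** *Almost everywhere, $|\varphi_r(x)|\lesssim\sum_v\mathbf 1\{|L^{-1}(x-rv)|\le C\}$, where $v$ runs over the vertices of $K$.*

*Proof.* The Brianchon–Gram identity [BR15] states that $\mathbf 1_{rK}$ is the sum, over all non-empty faces $F$, of $(-1)^{\dim F}$ times the indicator of the tangent cone at $F$. If $\dim F\ge1$, this cone is invariant along an edge direction, so one of the differences annihilates it.

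Triangulate each vertex cone into simplicial cones spanned by edges. The $d$ differences along these edges turn the indicator of such a cone into $\pm$ the indicator of a parallelepiped. The remaining differences form a signed sum of its translates by vectors $h_I$. $\square$

Fix $w\ge0$ in $C_c^\infty((\frac12,1))$ with $\int w=1$, and let $\Gamma:=\{\zeta:\frac1{10}\le|\zeta_j|\le3\text{ for all }j\}$.

**Lemma 2.5.** *Let $L$ be admissible, and let $f$ lie in a bounded subset of Schwartz space with $\operatorname{supp}\hat f\subset\Gamma$. Then there is $g$, with $\operatorname{supp}\hat g\subset\Gamma$ and Schwartz seminorms bounded independently of $L$, such that for all $z$ and $R$,*
$$\langle\nu,f(L^{-1}R^{-1}(\cdot-z))\rangle=\iint g(u)\,X_L(z+RLu,R,r)\,w(r)\,dr\,du.\tag{2.3}$$

*Proof.* We first show that, on $\Gamma$ and with all derivatives,
$$|L|^{-1}\int\widehat{\mathbf 1_{rK}}(L^{-1}\zeta)\,w(r)\,dr=\frac{\pm1}{(2\pi i)^d\zeta_1\cdots\zeta_d}+O(\eta).\tag{2.4}$$
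Put $\xi=L^{-1}\zeta$ in (2.1). For a face $F_j$, let $k\ge j$ be the largest index with $P_je_k\ne0$. As a linear function of $\zeta$, we have $\ell_kP_j\xi=\zeta_kP_je_k+O(\eta)$. So the $j$-th factor in (2.1) is $O(\ell_k)$ with all derivatives. This is $O(\eta\ell_j)$ unless $F_j$ is parallel to $\operatorname{span}(e_1,\dots,e_j)$.

If $v\ne0$ has last non-zero coordinate $k$, then $|v\cdot\xi|\sim\ell_k^{-1}$. Hence $\hat w(v\cdot\xi)$ and its $\zeta$-derivatives are $O(\eta)$. Only the flag fixed above remains. For it, $n_j=\pm e_j$, which proves (2.4).

Next, $h_u\cdot\xi=\zeta_{j(u)}/10+O(\eta)$, so the factors $1-e^{-2\pi ih_u\cdot\xi}$ stay away from zero on $\Gamma$. Thus
$$\Phi(\zeta):=|L|^{-1}\int\hat\varphi_r(L^{-1}\zeta)\,w(r)\,dr$$
has bounded derivatives and satisfies $|\Phi|\gtrsim1$ on $\Gamma$. With $\hat g:=\hat f/\Phi$ we obtain $f(L^{-1}x)=\iint g(u)\varphi_r(x-Lu)w(r)\,dr\,du$, and (2.3) follows. $\square$

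**Corollary 2.6.** *For $m\in\mathbb Z^d\setminus\{0\}$, we have $|\hat\nu(m)|\lesssim|m|^d\Delta$.*

*Proof.* Taking a Fourier coefficient in $x$ gives
$$|\hat\nu(m)|\iint|\widehat{\mathbf 1_{rK}}(R^{-1}m)|\,dR\,dr\le\Delta.$$
The integral is positive by analyticity. For large $|m|$, take $\ell_j=\eta^{j-d}/|m|$. A fixed proportion of the sphere of radius $|m|$ then lies in $L^{-1}\Gamma$, so (2.4) bounds the integral below by $c|m|^{-d}$. $\square$

### 2.3 Empty and Overfull Boxes

Let $\mu(E):=\nu(x_0+R_0E)$, with $(x_0,R_0)$ uniformly random in $\mathbb T^d\times\mathrm{SO}(d)$. The law of $\mu$ is invariant under rigid motions, and $\mathbb E\mu(E)=N|E|$.

Except in Section 3 and in Step 5 of Section 4.4, we now form $D$ and $X_L$ with $\mu$ in place of $\nu$. Then (2.3) holds for $\mu$, and
$$\mathbb E\int_0^1|D(x,R,r)|\,dr=\Delta\qquad\text{for every fixed }x,R.\tag{2.5}$$

Fix an everywhere positive Schwartz function $\beta$ with $\int\beta=1$, such that $\hat\beta$ has compact support and is positive on $[-1,1]^d$. For example, convolve a Gaussian with $|\hat\phi|^2$ for a wide even bump $\phi\ge0$, and normalise. Set $Y_L:=\langle\mu,\beta(L^{-1}\cdot)\rangle$.

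Fluctuations around a mean $H$ will be measured by
$$\Psi_H(y):=\min(y^2/H,|y|),\qquad G_H(y):=\min(y^2/H,H)\le\Psi_H(y).$$
Both functions are $2$-Lipschitz, and $\Psi_H$ is comparable to the convex function $\sqrt{H^2+y^2}-H$. Their square roots are subadditive, so for positive weights $\omega_i$,
$$\Psi_H\Big(\sum_iy_i\Big)\le\Big(\sum_i\omega_i^{-1}\Big)\sum_i\omega_i\Psi_H(y_i),\qquad\text{and likewise for }G_H.\tag{2.6}$$

**Lemma 2.7.** *There is a constant $h>0$ such that, for every $y$ and every matrix $Q$ with $0<H:=N\det Q\le h$,*
$$\mathbb P\big(\langle\mu,\beta(Q^{-1}(\cdot-y))\rangle\le H/2\big)\ge\tfrac12.$$

*Proof.* Choose a ball $O$ outside which $\beta$ has integral at most $\frac18$. By Markov's inequality, the contribution from outside $y+QO$ exceeds $H/2$ with probability at most $\frac14$. The set $y+QO$ contains an atom with probability at most $h|O|\le\frac14$. $\square$

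**Lemma 2.8.** *Let $H=N|L|$ and $B\in\mathbb N$, and let $L'$ be $L$ with $\ell_d$ multiplied by $B$. If $Y=Y_L$, or $Y=X_L(x,R,r)$ with $L$ admissible, then*
$$\mathbb E\,|Y|\mathbf 1\{|Y|>CBH\}\lesssim B^{-1}\,\mathbb E\Psi_{BH}(Y_{L'}-BH).$$

*Proof.* The box $L'[0,1)^d$ is a stack of $B$ translates of $L[0,1)^d$. Their masses $Z_i$ are identically distributed, and $\sum Z_i\le C'Y_{L'}$. Hence
$$\sum_{i=1}^B(Z_i-2C'BH)_+\le C'(Y_{L'}-2BH)_+\le C'\Psi_{BH}(Y_{L'}-BH).$$
Thus $\mathbb E(Z_1-2C'BH)_+$ satisfies the asserted bound. By the decay of $\beta$, or by Lemma 2.4, $|Y|$ is almost surely at most a constant times a convex combination of variables distributed like $Z_1$. Convexity finishes the proof. $\square$

### 2.4 The Ridgelet Construction

Let $n:=\lfloor\gamma\log_2N\rfloor$, where $\gamma=\gamma(d)>0$ is small and $N$ is large. A *shape* $s\in\mathbb Z^d$ determines $L_s=\operatorname{diag}(\ell_1,\dots,\ell_d)$ by
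$$\ell_i=2^{-10in-s_i}\quad(i<d),\qquad H_s:=N|L_s|=2^{2n+s_d}.$$
Its angular resolutions are $\alpha_i:=\ell_d/\ell_i$ for $i<d$. We write $|s|$ for the maximum norm of a shape. If $|s|\le n$, then $L_s$ is admissible, $\ell_i\ge N^{-O(\gamma)}$ for $i<d$, and $\ell_d=N^{-1+O(\gamma)}$.

The shape $s[j]:=s+je_d$ has the same long sides as $s$ and is $2^j$ times as thick. Our basic quantity is
$$V(s):=\mathbb E\Psi_{H_s}(Y_{L_s}-H_s)+N^{-1}.$$

For $a\in\mathbb R^{d-1}$, let $S_ax:=(x',x_d-a\cdot x')$. We use a sheared, multi-parameter variant of the frame in [Gr12].

**Definition 2.9.** Choose real smooth functions $\theta$ and $\chi$ as follows. The function $\theta$ is even, is supported in $\frac18\le|\tau|\le\frac12$, and satisfies $\sum_{j\in\mathbb Z}\theta(2^j\tau)^2=1$ for $\tau\ne0$. The function $\chi$ is supported in $[-1,1]^{d-1}$ and satisfies $\sum_{k\in\mathbb Z^{d-1}}\chi(\cdot+k)^2=1$. Put $\hat\psi(\zeta):=\theta(\zeta_d)\chi(\zeta'/\zeta_d)$.

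An index of shape $s$ is a pair $\lambda=(z_\lambda,a_\lambda)$ with $a_\lambda\in\prod_i\alpha_i\mathbb Z$ and $z_\lambda\in S_{a_\lambda}^{-1}L_s\mathbb Z^d$. We set
$$[x]_\lambda:=L_s^{-1}S_{a_\lambda}(x-z_\lambda),\qquad\psi_\lambda(x):=\psi([x]_\lambda),\qquad c_\lambda:=\langle\mu,\psi_\lambda\rangle.\qquad\triangle$$

Since $\hat\psi$ is supported in a unit cube, Fourier series show that, for each shape,
$$f\mapsto|L_s|^{-1}\sum_\lambda\langle f,\psi_\lambda\rangle\psi_\lambda\quad\text{is the Fourier multiplier }\theta(\ell_d\xi_d)^2.\tag{2.7}$$
In particular, $\|\sum b_\lambda\psi_\lambda\|_2^2\le|L_s|\sum|b_\lambda|^2$.

Let $R_a$ rotate $e_d$ to $(-a,1)/\langle a\rangle$ within the plane of these vectors. Then $S_aR_a$ preserves $\{x_d=0\}$. Its diagonal blocks are $I+O(|a|^2)$ and its upper right block is $O(|a|)$. Consequently, for admissible $L$,
$$\|L^{-1}S_aR_aL-I\|\lesssim\big(|a|^2\ell_1+|a|\ell_d\big)/\ell_{d-1}.\tag{2.8}$$
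Finally, put $\Theta:=N^{-9/10}$.

**Lemma 2.10.** *Let $\lambda$ have shape $s$.*

*(a) Suppose $|s_i|\le n$ for $i<d$, $\ell_d\le N^{-1/(4d)}$ and $|a_\lambda|\le N^{-1/(5d)}$. Then, for every $a\in a_\lambda+\prod_i[2\alpha_i,3\alpha_i)$,*
$$|c_\lambda|\lesssim|L_s|^{-1}\iint\langle[x]_\lambda\rangle^{-d-3}\,|X_{L_s}(x,R_a,r)|\,dr\,dx.$$
*In particular, $\mathbb E|c_\lambda|\lesssim\Delta$.*

*(b) Suppose $|s|\le n$ and $|a_\lambda|_\infty\le2\Theta$. Then $\mathbb E\Psi_{H_s}(c_\lambda)\lesssim V(s)$.*

*Proof.* For (a), write $\psi_\lambda=f(L_s^{-1}R_a^{-1}(\cdot-z_\lambda))$ and $t_i:=(a-a_\lambda)_i/\alpha_i\in[2,3)$. By (2.8), $f$ is $\psi$ composed with $S_{-t}(I+o(1))$. Its spectrum lies within $o(1)$ of the points $(\zeta'+t\zeta_d,\zeta_d)$ with $\zeta\in\operatorname{supp}\hat\psi$. All coordinates of these points have modulus in $[\frac18,2]$. So Lemma 2.5 applies, and (2.5) gives the last claim.

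For (b), fix a Schwartz function $f$. By (2.8) and $\mathbb E\mu=N\,dx$, we have for $|s|\le n$ and $|a|_\infty\le2\Theta$
$$\mathbb E\big|\big\langle\mu,\ f(L_s^{-1}S_a(\cdot-z))-f(L_s^{-1}R_a^{-1}(\cdot-z))\big\rangle\big|\lesssim N^{-1}.\tag{2.9}$$
By invariance we may thus assume $\lambda=(0,0)$. Write $\psi=g*\beta$, where $g$ is a Schwartz function with $\int g=0$. Then $c_\lambda$ is an integral, against $g$, of translates of $Y_{L_s}-H_s$. Jensen's inequality gives the claim. $\square$

## 3 Grids & Benchmark Rates

The following bounds are essentially those of [BC93b, BCT97]. We include a proof that covers every $N$.

**Proposition 3.1.** *The upper bounds in Theorem 1.1 hold.*

*Proof.* Integrate (2.2) over the sphere of radius $\rho\ge1$. For each flag, use as local coordinates all $n_j\cdot\xi$ except the largest. This gives
$$\int_{\mathbb S^{d-1}}|\widehat{\mathbf 1_{rK}}(\rho\omega)|^p\,d\omega\lesssim\begin{cases}\rho^{-d}\log^{d-1}(2\rho),&p=1,\\ \rho^{1-d-p},&p>1.\end{cases}$$
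Let $N=M^d$ and take the grid $M^{-1}\mathbb Z^d$. The non-zero Fourier coefficients of $D(\cdot,R,r)$ have moduli $N|\widehat{\mathbf 1_{rK}}(MR^{-1}m)|$ with $m\ne0$. For $1<p\le2$, Parseval's identity and $\ell^p\subset\ell^2$ give
$$\|D\|_p^p\lesssim N^p\sum_{m\ne0}(M|m|)^{1-d-p}\lesssim M^{(d-1)(p-1)}.$$
For $p=1$, convolve $\mathbf 1_{rK}$ with a Gaussian of width $1/N$. This changes $D$ by $O(1)$ in $L^1$, so
$$\|D\|_1\lesssim1+\sum_{m\ne0}|m|^{-d}\log^{d-1}(2M|m|)\,e^{-\pi|Mm|^2/N^2}\lesssim\log^d(2N).$$
For general $N$, subtract the largest possible $d$-th power and repeat. The remainder is $O(N^{1-1/d})$, so the bounds for the successive grids, translated to be disjoint, sum geometrically. $\square$

## 4 Lower Bounds

### 4.1 Main Theorem

**Theorem 4.1.** *Let $\nu\ge0$ have mass $N\ge2$ and be supported on at most $N$ points of $\mathbb T^d$. Then*
$$\|D\|_1\gtrsim(\log N)^d,\qquad\|D\|_p\gtrsim N^{(1-\frac1d)(1-\frac1p)}\quad(1\le p\le2).$$

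Together with Proposition 3.1, this proves Theorem 1.1. The first estimate rests on two results. Proposition 4.2 expresses the fluctuations of short plates through the coefficients of long ones. Proposition 4.4 shows that the relevant coefficients draw on disjoint parts of $|D|$.

Until Step 5 we assume that $N$ is large and that $\Delta\le n^d$, since otherwise there is nothing to prove. On the space of positions and slopes we use
$$d\sigma:=\Theta^{1-d}\,dx\,da,\qquad\Omega_i:=\{(x,a):|x|_\infty\le i,\ |a|_\infty\le i\Theta\}.$$
For $|s|\le n$, let $\Lambda_s$ be the set of indices of shape $s$ lying in $\Omega_2$. Each has weight $\sigma_s:=\Theta^{1-d}|L_s|\prod_i\alpha_i$, and $\sigma_s\#\Lambda_s\lesssim1$. Set $j_0:=\lceil(d+1)\log_2n\rceil$.

### 4.2 Localisation in Angle

**Proposition 4.2.** *Let $|s|\le\frac34n$, let $0\le t\le4n$ be an integer, and put $T:=2^t$. Let $s^-:=s+t(1,\dots,1,1-d)$ be the shape with the same thickness as $s$ and long sides divided by $T$. Define*
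$$F(y,b):=\langle\mu,\beta(L_{s^-}^{-1}S_b(\cdot-y))\rangle-H_{s^-}.$$
*Then, for $(y,b)\in\Omega_1$,*
$$F=\sum_{-C\le j\le j_0}\mathcal T_jc+\mathcal E,\qquad\mathcal T_jc:=\sum_{\lambda\in\Lambda_{s[j]}}\kappa_\lambda c_\lambda,\qquad\mathbb E|\mathcal E(y,b)|\lesssim n^{-1}.\tag{4.1}$$
*The kernels $\kappa_\lambda$ are deterministic. With $\alpha_i$ belonging to $s[j]$, they satisfy*
$$|\kappa_\lambda(y,b)|\lesssim2^{-j}T^{1-d}\langle[y]_\lambda\rangle^{-d-3}\,\mathbf 1\{|(b-a_\lambda)_i|\le C_0T\alpha_i\text{ for all }i\}.\tag{4.2}$$
*Furthermore, for every array $(\tilde c_\lambda)$,*
$$\int\Psi_{H_{s^-}}(\mathcal T_j\tilde c)\,d\sigma\lesssim2^{-j}\sigma_{s[j]}\sum_{\lambda\in\Lambda_{s[j]}}\Psi_{H_{s[j]}}(\tilde c_\lambda).\tag{4.3}$$

*Proof.* Let $\beta_{y,b}$ be the test function in $F$. Let $J$ be the largest index for which $s[J]$ has thickness at most $N^{-1/(4d)}$. Expand $\beta_{y,b}$ by (2.7) over the shapes $s[j]$ with $j\le J$. The coefficients are
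$$\kappa_\lambda(y,b):=|L_{s[j]}|^{-1}\langle\beta_{y,b},\psi_\lambda\rangle.$$

The remainder of this expansion has spectrum in $|\xi|\lesssim N^{1/(4d)}$. Its Fourier transform is bounded by $|L_{s^-}|$, with equality at $0$. By Corollary 2.6, its integral against $\mu$ is
$$H_{s^-}+O(|L_{s^-}|N^{1/2}\Delta)=H_{s^-}+O(N^{-1/3}).$$

Let $\ell_i$ now denote the sides of $s[j]$. A frequency common to $\beta_{y,b}$ and $\psi_\lambda$ exists only if $j\ge-C$. It satisfies
$$|\xi_d|\sim\ell_d^{-1},\qquad|\xi_i+(a_\lambda)_i\xi_d|\lesssim\ell_i^{-1},\qquad|\xi_i+b_i\xi_d|\lesssim T\ell_i^{-1}.$$
This gives the restriction on $b$ in (4.2). Under this restriction, the matrix $L_{s[j]}^{-1}S_{a_\lambda-b}L_{s^-}$ is bounded. Since $|L_{s^-}|/|L_{s[j]}|=2^{-j}T^{1-d}$, a change of variables gives (4.2) for all $j\le J$.

It follows that $\sum_\lambda|\kappa_\lambda|\lesssim2^{-j}$ at scale $j$. For small $\gamma$, all contributing indices satisfy the hypotheses of Lemma 2.10(a). So the terms with $j>j_0$ have total expected modulus $\lesssim2^{-j_0}\Delta\le n^{-1}$. For $j\le j_0$, the contributing slopes satisfy $|a_\lambda|_\infty\le2\Theta$, and the terms with $|z_\lambda|_\infty>2$ contribute $O(\ell_1^3\Delta)$. This proves (4.1).

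Integrating (4.2) gives
$$\int|\mathcal T_j\tilde c|\,d\sigma\lesssim2^{-j}\sigma_{s[j]}\sum|\tilde c_\lambda|.$$
For fixed $b$, Young's inequality and the bound following (2.7) give
$$\int|\mathcal T_j\tilde c|^2\,dy\le|L_{s^-}|^2|L_{s[j]}|^{-1}\sum|\tilde c_\lambda|^2,$$
where only the slopes allowed by (4.2) occur in the sum. Integration in $b$ yields
$$H_{s^-}^{-1}\int|\mathcal T_j\tilde c|^2\,d\sigma\lesssim2^{-j}\sigma_{s[j]}H_{s[j]}^{-1}\sum|\tilde c_\lambda|^2.$$
Use the $L^1$-bound for the entries with $|\tilde c_\lambda|>H_{s[j]}$ and the $L^2$-bound for the others. With (2.6), this proves (4.3). $\square$

### 4.3 Localisation in Space

Fix a set $\mathcal S$ of shapes with $|s|\le\frac34n$, and a power of two $1\le A\le2^{j_0}$. Put
$$T:=2^{\lfloor\sqrt n/(4d)\rfloor},\qquad B:=B_0A,\qquad q:=4d(3d+10)\log_2B.$$
Here $B_0$ is a large power of two, chosen in Step 4. Implicit constants will not depend on $B_0$, provided $N$ is large in terms of $B_0$.

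Group the shapes in $\mathcal S$ into *chains*. Two shapes belong to the same chain if they have the same $s_d$, hence the same $H_s$, and are congruent modulo $q$. Order each chain linearly, by $\prec$, so that $\sum_{i<d}s_i$ is non-increasing.

Suppose $s'\prec s$ and $k=|s-s'|$. Then $s_i'-s_i\ge k/d$ for some $i<d$. Along a chain, $\alpha_i$ is proportional to $2^{s_i+s_1+\dots+s_{d-1}}$, so
$$\alpha_i(s')\ge2^{k/d}\alpha_i(s).\tag{4.4}$$

**Definition 4.3.** An index $\lambda\in\Lambda_s$ has *level $A$* if $H_s/A<|c_\lambda|\le2H_s/A$, with the upper restriction omitted for $A=1$. Its *cell* is
$$Q_\lambda:=\{x:|[x]_\lambda|_\infty\le B\}\times\Big(a_\lambda+\prod_i[-3\alpha_i,3\alpha_i)\Big)\subset\Omega_3.$$
Let $U_s$ be the union of the cells of level $A$ and shape $s$, and let $U_{\prec s}:=\bigcup_{s'\prec s}U_{s'}$. An index of level $A$ is *good* if $\sigma(Q_\lambda\cap U_{\prec s})\le B^{-3}\sigma_s$, and *bad* otherwise. Finally, set
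$$\mathcal C_s:=\bigcup_{\lambda\in\Lambda_s\text{ bad}}\{(y,b):|[y]_\lambda|_\infty\le B,\ |(b-a_\lambda)_i|\le C_0T\alpha_i\text{ for all }i\}.\qquad\triangle$$

By (4.2), the bad indices have little influence outside $\mathcal C_s$. For indices of level $A$, we have
$$\Psi_{H_s}(c_\lambda)\sim|c_\lambda|/A\ge H_s/A^2.\tag{4.5}$$

**Proposition 4.4.** *With $W^*:=\sum_{s\in\mathcal S}\big(V(s)+V(s[\log_2B])\big)$, we have*
$$\mathbb E\sum_{s\in\mathcal S}\sigma_s\sum_{\lambda\in\Lambda_s\text{ good}}|c_\lambda|\lesssim(\log B)^d\Delta+B^{-1}W^*,\tag{4.6}$$
$$\sum_{s\in\mathcal S}H_s\,\mathbb E\sigma(\mathcal C_s)\lesssim T^{d-1}B^{-2}W^*.\tag{4.7}$$

*Proof of (4.6).* Fix $s$ and write $H=H_s$ and $X=X_{L_s}(x,R_a,r)$. Let $\omega_\lambda(x,a)$ equal $\langle[x]_\lambda\rangle^{-d-3}$ for $a\in a_\lambda+\prod_i[2\alpha_i,3\alpha_i)$, and zero otherwise. Then $\sum_\lambda\omega_\lambda\lesssim1$ and $\int\omega_\lambda\,d\sigma\lesssim\sigma_s$. Lemma 2.10(a) gives
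$$\sigma_s|c_\lambda|\lesssim\iint\omega_\lambda|X|\,dr\,d\sigma.\tag{4.8}$$
Call the points $(x+R_ah_I,a)$ the *nodes* of $(x,a)$. For good $\lambda$, we split the integral into four regions.

1. The region $|X|\le cH/A$ contributes $O(c\,\sigma_sH/A)$. For small $c$, this is absorbed by the left side of (4.8).

2. Next, consider the region where $|X|\le CBH$ and some node lies outside $Q_\lambda\setminus U_{\prec s}$. A node outside $Q_\lambda$ forces $|[x]_\lambda|\gtrsim B$. Together with the goodness of $\lambda$, this shows that $\omega_\lambda$ has integral $\lesssim B^{-3}\sigma_s$ over the region. The contribution is $O(B^{-2}H\sigma_s)$, which is absorbed for large $B_0$.

3. By Lemma 2.8, the region $|X|>CBH$ contributes $\lesssim B^{-1}V(s[\log_2B])$ in expectation, after summing over $\lambda$.

4. On the remaining region, $cH/A<|X|\le CBH$ and all nodes lie in $U_s\setminus U_{\prec s}$. At one of them, $|D|\gtrsim|X|$. Summed over $\lambda$, the contribution is therefore
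$$\lesssim\int_{U_s\setminus U_{\prec s}}\int_0^1D_H(x,R_a,r)\,dr\,d\sigma,\qquad D_H:=\min(|D|,BH)\,\mathbf 1\{|D|\ge c'H/A\}.$$

Within a chain, the sets $U_s\setminus U_{\prec s}$ are disjoint subsets of $\Omega_3$. There are at most $q^{d-1}$ chains for each $H$. Summing over powers of two, we have $\sum_HD_H\lesssim|D|\log B$. Now (2.5) gives (4.6). $\square$

*Proof of (4.7).* The sum of $|s-s'|^{-d}$ over $s'\prec s$ is bounded. So for each bad $\lambda\in\Lambda_s$ there is $s'\prec s$, with $k=|s-s'|$, such that
$$\sigma(Q_\lambda\cap U_{s'})\ge cB^{-3}k^{-d}\sigma_s.\tag{4.9}$$
Fix $s'$, take $i$ from (4.4), and let $M:=\min(T,2^{\lfloor k/d\rfloor})\ge4$. All $\alpha$'s below belong to $s$. The ratio $\alpha_i(s')/\alpha_i(s)$ is a power of two. Hence $\mathbf 1_{U_{s'}}(x,a)$, as a function of $a_i$, is constant on each interval of the grid $M\alpha_i\mathbb Z$.

Divide the slopes of shape $s$ into groups $\mathfrak g=\{a^0+l\alpha_ie_i:0\le l<M\}$, where $a^0_i\in M\alpha_i\mathbb Z$. Let $I_{\mathfrak g}$ be the box given by
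$$(a-a^0)_i\in[-M\alpha_i,2M\alpha_i),\qquad(a-a^0)_j\in[-3\alpha_j,3\alpha_j)\quad(j\ne i).$$
These boxes have bounded overlap. Let $u_{\mathfrak g}(x)\in[0,1]$ be the mean of $\mathbf 1_{U_{s'}}(x,\cdot)$ over $I_{\mathfrak g}$.

If $a_\lambda\in\mathfrak g$, the constancy in $a_i$ shows that the mean of $\mathbf 1_{U_{s'}}(x,\cdot)$ over the slopes of $Q_\lambda$ is at most $3u_{\mathfrak g}(x)$. Thus (4.9) implies that $u_{\mathfrak g}$ has mean $\gtrsim B^{-d-3}k^{-d}$ on the plate $\{|[x]_\lambda|_\infty\le B\}$.

Apply Lemma 2.1 in the coordinates $(BL_s)^{-1}S_{a^0}x$, with $x_i$ in place of $x_1$. Since $u_{\mathfrak g}^2\le u_{\mathfrak g}$, the union of these plates has volume
$$\lesssim B^{2d+6}k^{2d}\log M\int u_{\mathfrak g}\,dx.$$
The slopes $b$ which this group contributes to $\mathcal C_s$ fill a set of volume $\lesssim T^{d-1}M^{-1}|I_{\mathfrak g}|$. Summing over $\mathfrak g$ and $s'$, we obtain
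$$\sigma(\mathcal C_s)\lesssim T^{d-1}B^{2d+6}\sum_{s'\prec s}k^{2d}\,\frac{\log M}{M}\,\sigma(U_{s'}).$$

By (4.5) and Lemma 2.10(b), $H_s\,\mathbb E\sigma(U_{s'})\lesssim B^{d+2}V(s')$. For fixed $s'$,
$$\sum_{s\succ s'}k^{2d}\frac{\log M}{M}\lesssim\sum_{q\le k\le2n}k^{3d}\big(2^{-k/(2d)}+T^{-1/2}\big)\lesssim2^{-q/(4d)}+n^{3d+1}T^{-1/2}.$$
This is $\lesssim B^{-3d-10}$, by the choice of $q$ and because $T$ grows faster than every power of $n$. Now (4.7) follows. $\square$

### 4.4 Proof of Theorem 4.1

Let $W(\rho):=\sum_{|s|\le\rho}V(s)$. We will find $\rho$ with $n^d\lesssim W(\rho)\lesssim\Delta$.

**Step 1 – Preparations.**
Let $|s|\le\frac34n$. Proposition 4.2 with $t=0$, evaluated at $(0,0)$, and Lemma 2.10(a) give $V(s)\lesssim n^d$.

Now choose $t\le4n$ so that $2^{1-d}h<H_{s^-}\le h$. By Lemma 2.7, $\mathbb E\Psi_{H_{s^-}}(F)\gtrsim1$ at every point of $\Omega_1$. Integrate over $\Omega_1$ and apply (4.1), (2.6) with weights $2^{j/2}$, (4.3) and Lemma 2.10(b). This gives
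$$1\lesssim\sum_{-C\le j\le j_0}2^{-j/2}V(s[j])+n^{-1}.$$
Summing over $|s|\le n/5$, we find $W(n/4)\gtrsim n^d$.

On the other hand, $W(3n/4)\lesssim n^{2d}$, so $W$ can double only $O(\log n)$ times in between. Hence there is $\rho\in[n/4,n/2]$ with
$$W:=W(\rho)\gtrsim n^d,\qquad W(\rho+\sqrt n)\le2W.\tag{4.10}$$

From now on, let $t=\lfloor\sqrt n/(4d)\rfloor$ and $\mathcal S=\{s:|s|\le\rho+\sqrt n/2\}$. Then $W^*\le4W$ in Proposition 4.4. Each $s^-$ with $|s^-|\le\rho$ determines a shape $s$ and a function $F$ as in Proposition 4.2, and all $s[j]$ in (4.1) belong to $\mathcal S$. Sums over $s^-$ below run over this range.

**Step 2 – Removing overfull plates.**
Let $B_1$ be a power of two. Lemma 2.8 gives
$$V(s^-)\lesssim B_1\,\mathbb EG_{H_{s^-}}(Y_{L_{s^-}}-H_{s^-})+B_1^{-1}V(s^-[\log_2B_1])+N^{-1}.$$
Sum over $s^-$. If $B_1$ is a sufficiently large constant, (4.10) lets us absorb the last two terms. By invariance and (2.9),
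$$W\lesssim\sum_{s^-}\mathbb E\int_{\Omega_1}G_{H_{s^-}}(F)\,d\sigma.\tag{4.11}$$

**Step 3 – Splitting the coefficients by size.**
Let $c^A$ be the restriction of $c$ to the indices of level $A$, for $A=1,2,4,\dots,2^{j_0}$. The remaining coefficients satisfy $\Psi_{H_{s[j]}}(c_\lambda)\le2^{-j_0}|c_\lambda|$. By (4.3) and Lemma 2.10(a), they contribute $O(n^{-1})$ for each $s^-$, as does $\mathcal E$. Thus (2.6) and (4.11) give
$$W\lesssim n^{d-1}+\sum_{j,A}2^{j/2}A^{1/2}\sum_{s^-}\mathbb E\int_{\Omega_1}G_{H_{s^-}}(\mathcal T_jc^A)\,d\sigma.\tag{4.12}$$

**Step 4 – Good and bad coefficients.**
Fix $j$ and $A$. We bound the inner sum in (4.12) in three parts.

On $\mathcal C_{s[j]}$, we use $G_{H_{s^-}}\le H_{s^-}=2^{-j}T^{1-d}H_{s[j]}$. By (4.7), these sets contribute $\lesssim2^{-j}B^{-2}W$.

Outside $\mathcal C_{s[j]}$, we split $c^A$ into its bad and good parts, using (2.6). For bad $\lambda$, (4.2) shows that $|\kappa_\lambda|$ has integral $\lesssim2^{-j}B^{-3}\sigma_{s[j]}$ over this region. By $G_H(y)\le|y|$, (4.5) and Lemma 2.10(b), the bad part contributes
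$$\lesssim2^{-j}B^{-3}AW\le2^{-j}B^{-2}W.$$

By (4.3), (4.5) and (4.6), the good part contributes
$$\lesssim2^{-j}A^{-1}\big((\log B)^d\Delta+B^{-1}W\big).$$

Insert these bounds in (4.12) and recall that $B=B_0A$. The sums over $j$ and $A$ converge, so
$$W\lesssim n^{d-1}+(\log B_0)^d\Delta+B_0^{-1}W.$$
Fix $B_0$ large enough to absorb the last term. Since $W\gtrsim n^d$, we conclude that $\Delta\gtrsim n^d\sim(\log N)^d$ for large $N$.

**Step 5 – The $L^p$-estimate, and small $N$.**
We return to $\nu$ and drop the assumptions on $N$ and $\Delta$. Let $1\le p\le2$, and let $L=\operatorname{diag}(\eta,\dots,\eta^{d-1},\delta)$ with $\delta$ small. Choose a smooth, even $\hat f\ge0$, supported in $\Gamma$ and equal to $1$ where all $|\zeta_j|\in[\frac14,2]$.

Average the right side of (2.3) over $R$. Since $X_L$ is a sum of translates of $D$, this defines a linear operator $D\mapsto\mathcal UD$ from functions of $(x,R,r)$ to functions on $\mathbb T^d$. Its $L^1$-norm is $\lesssim1$.

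At a given frequency $m$, only rotations with $LR^{-1}m\in\Gamma$ contribute, and these have measure $\lesssim\delta^{d-1}$. By Cauchy–Schwarz and Parseval, the $L^2$-norm of $\mathcal U$ is $\lesssim\delta^{(d-1)/2}$. Interpolation gives
$$\|\mathcal UD\|_p\lesssim\delta^{(d-1)(1-1/p)}\|D\|_p.$$

By (2.3), $\mathcal UD$ arises from $\nu$ through the radial multiplier $|L|\int\hat f(LR^{-1}\xi)\,dR$. Parametrise the unit sphere near $\pm e_d$ by $(\delta v,\pm\sqrt{1-\delta^2|v|^2})$. The multiplier then takes the form $\delta^d\phi_\delta(\delta|\xi|)$, where $\phi_\delta\gtrsim1$ on $[\frac12,2]$ with uniformly bounded derivatives.

Consequently, the smooth Littlewood–Paley piece of $\nu$ at frequency $1/\delta$ has $L^p$-norm
$$\lesssim\delta^{-d+(d-1)(1-1/p)}\|D\|_p.$$
Bounded non-zero frequencies are covered by Corollary 2.6. Let $\delta_0=cN^{-1/d}$ and $\beta_0=\delta_0^{-d}\beta(-\,\cdot/\delta_0)$. Summing the pieces gives
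$$\|\nu*\beta_0-N\|_p\lesssim\delta_0^{-d+(d-1)(1-1/p)}\|D\|_p.$$
For small $c$, the argument of Lemma 2.7, with random translations only, bounds the left side below by $N/4$. This proves the second estimate of the theorem. Its case $p=1$ also gives the first estimate for bounded $N$. $\square$

### 4.5 Implications

**Remark 4.5.** The two sources of logarithms can be read off from (4.6). The volume $H$ of the plates selects a range of heights of $D$ and supplies one factor $\log N$. Shapes of equal volume occupy disjoint regions and supply the other $d-1$. This is consistent with the Cauchy limit laws for toral translations in [Ke60, DF20]. Those results rely on arithmetic structure, which the present proof does not require. $\triangle$

**Remark 4.6.** In [OG16], the function is piecewise smooth, and localisation bounds its coefficients directly. Here $\nu$ has no regularity, and positivity replaces it. Through Lemmas 2.4 and 2.8, positivity prevents tall, narrow peaks of $D$ from accounting for the coefficients of many shapes at once. $\triangle$

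## 5 Conclusion

The upper bounds of Beck–Chen and Brandolini–Colzani–Travaglini give the true order of the discrepancy for similar copies of any convex polytope, in every dimension and for all $1\le p\le2$.

Two related problems are not settled here. The first is the case of a fixed dilation, since we used the average over $r$ to isolate one vertex. The second is the half-plane problem of [BC93a], where the test sets have no moving vertices.
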